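\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\bD}{\mathbf D}
\newcommand{\rot}{\mathfrak r}
\newcommand{\ax}{\mathfrak a}
\newcommand{\kk}{\mathsf k}

\title[Ill-posedness above the critical regularity]{Ill-posedness above the critical regularity for the vacuum Einstein equations with a translational Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vacuum Einstein equations with a spacelike translational Killing field reduce to an energy critical Einstein-wave map system in $2+1$ dimensions. A local theory at the critical level has been proposed as the route to large data global regularity for this system. We show that well-posedness fails even above that level. There is $s_0>1$ such that the system is ill-posed in $H^s$ for $1<s\le s_0$, near Minkowski space and in every gauge. The cause is an infinite chain of gravitational deflections, which amplifies an arbitrarily small perturbation to a fixed size and breaks a reflection symmetry of the data. The proof rests on a scale invariant a priori bound for the metric which uses only the dominant energy condition.
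\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the vacuum Einstein equations with a spacelike translational Killing field do not depend continuously on their data in a range of Sobolev spaces lying strictly above the energy space. The failure occurs for arbitrarily small data, already for polarized waves, and no choice of coordinates removes it. We begin with the semilinear model of the problem, for which the opposite is true.

\subsection{Critical wave maps}

The wave map equation on $\R^{1+2}$ is critical in the energy space $\dot H^1\times L^2$. It is locally well-posed in $H^s$ for every $s>1$ \cite{KS}. Regularity and well-posedness for small energy are due to Tao \cite{Tao} and Tataru \cite{Tat}. For the target $\mathbb H^2$, global regularity holds for large data, see \cite{KrS,StT}. The large data proofs are built on the critical local theory.

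\subsection{The Einstein-wave map problem}

A $3+1$ vacuum metric with a spacelike translational Killing field is equivalent to a $2+1$ metric $g$ coupled to a wave map into $\mathbb H^2$ \cite{Mon}. In the polarized case the vacuum metric is $e^{-\sqrt2\phi}g+e^{\sqrt2\phi}dx_3^2$, and the equations are
\begin{equation}\label{eq:system}
G(g)=T:=d\phi\otimes d\phi-\tfrac12|d\phi|_g^2\,g,\qquad \square_g\phi=0 .
\end{equation}
Composition with a geodesic turns a solution of \eqref{eq:system} into an Einstein-wave map with any complete target. A counterexample for \eqref{eq:system} is therefore a counterexample for the full system.

We use Cauchy data $\bD$ on $\Sigma=\R^2\ni z=(x,y)$ with induced metric $e^{2\gamma}|dz|^2$, trace free second fundamental form $k$, and compactly supported $(\phi_0,\phi_1)=(\phi,n\phi)$, where $n$ is the future unit normal. They are \emph{asymptotically flat} if $\gamma=-\mu\log|z|+O(|z|^{-1})$ with $0\le\mu<1$, and $k=O(|z|^{-2})$. Convergence in $H^s_{loc}$ means convergence of $(\gamma,\phi_0)$ in $H^s_{loc}$ and of $(k,\phi_1)$ in $H^{s-1}_{loc}$. Smooth data have a unique maximal globally hyperbolic development \cite{CBG}.

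\subsection{The global existence conjecture and the critical regularity}

Andersson, Gudapati and Szeftel \cite{AGS} conjectured that asymptotically flat solutions with a translational Killing field are regular and geodesically complete, whatever their size. They proved the equivariant case. They also pointed out that the general case would probably require a local existence result at the critical level, in analogy with wave maps.

Small smooth localized data give global solutions, by work of Huneau \cite{Hun}. For the local problem, Choquet-Bruhat and Moncrief \cite{CBM} work at the level $H^2\times H^1$ on closed surfaces. Huneau and Luk \cite{HL} and Touati \cite{Tou} treat the asymptotically flat case in the elliptic gauge, and \cite{Tou} contains a blow-up criterion at the level of $H^2$. Without symmetry, the existence time is controlled by the $L^2$ norm of the curvature \cite{KRS}.

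In the negative direction, Lindblad \cite{Lin} showed that general quasilinear wave equations are ill-posed above the scaling exponent. Ettinger and Lindblad \cite{EL} showed that the Einstein equations in $3+1$ dimensions are ill-posed in $H^2$ in wave coordinates. In view of \cite{KRS}, the latter effect depends on the gauge. We are not aware of an earlier published obstruction to well-posedness above the scaling exponent for \eqref{eq:system}.

\subsection{Ill-posedness}

We write $B_\rho$ for the open disc of radius $\rho$ about the origin. The \emph{mirror image} of an object is its image under $y\mapsto-y$. Our main result is the following.

\begin{theorem}[Ill-posedness in every gauge]\label{thm:main}
There is $s_0>1$ with the following property. Every $H^{s_0}_{loc}$ neighbourhood of the flat data contains a sequence $\bD_N$ of smooth asymptotically flat data for \eqref{eq:system} which converges in $H^{s_0}_{loc}$ to data $\bD_\infty$ equal to their own mirror image, and for which the following holds.

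Let $(g_N,\phi_N)$ and $(\bar g_N,\bar\phi_N)$ be the future maximal developments of $\bD_N$ and of its mirror image. There are no $\rho>0$, $q>2$ and smooth coordinates $(\tau,\zeta)\in[0,\rho]\times B_\rho$ on these developments, equal to $(0,z)$ on $\Sigma$, in which
\begin{enumerate}
\item[(a)] $g_N$ and $\bar g_N$ converge uniformly to the same Lorentzian metric;
\item[(b)] $\pr g_N$ and $\pr\bar g_N$ are bounded in $L^\infty_\tau L^q_\zeta$;
\item[(c)] $\pr\phi_N-\pr\bar\phi_N\to0$ in $L^2$.
\end{enumerate}
The same is true along every subsequence.
\end{theorem}

If $s>1$, convergence of the two sequences of solutions to a common limit in $L^\infty_\tau(H^s\times H^{s-1})$ implies (a)--(c) by Sobolev embedding. Hence \eqref{eq:system} is not locally well-posed in $H^s$ for any $1<s\le s_0$, in any gauge. By interpolation, there is also no well-posedness in the energy space which includes persistence of $H^s$ bounds for some such $s$. For wave maps on Minkowski space, both kinds of well-posedness hold.

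The proof has two parts. The first shows that the metric cannot degenerate for as long as a solution with small data exists. The \emph{shadow} of $p\in J^+(\Sigma)$ is the compact set $\Sigma_p=J^-(p)\cap\Sigma$. For a unit vector $\omega\in\R^2$ put
\begin{equation}\label{eq:u}
u_\omega(p)=\max_{z\in\Sigma_p}(-\omega\cdot z),\qquad
\Psi=\tfrac12\big(u_{e_1}+u_{-e_1},\ u_{-e_1}-u_{e_1},\ u_{-e_2}-u_{e_2}\big).
\end{equation}
The map $\Psi$ depends only on the causal structure and on the coordinates of $\Sigma$. In Minkowski space it is $(t,x,y)$. Let
$$\D=\{p:\Sigma_p\subset B_1\},\qquad \D_R=\{p:\Sigma_p\subset\overline{B_R}\}.$$
In coordinates $(t,z)$, call a piecewise smooth curve \emph{gentle} if $|\dot t|\le|\dot z|/2$ and $\dot z$ stays within an angle $\pi/4$ of a fixed direction.

\begin{theorem}[A priori bound for the metric]\label{thm:apriori}
Let $(M,g)$ be a smooth globally hyperbolic $2+1$ spacetime satisfying the dominant energy condition, with Cauchy surface $(\R^2,e^{2\gamma}|dz|^2,k)$. Assume that, for a sufficiently small $\delta$ and every segment $I\subset[-2,2]^2$,
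\begin{equation}\label{eq:small}
\sup_I|\gamma|+\int_I\big(|\nabla\gamma|+|k|\big)\le\delta .
\end{equation}
Then the $u_\omega$ are locally Lipschitz on $\D$. The map $\Psi$ is a uniform limit of smooth coordinate systems $(t,x,y)$ on $\D$, equal to $(0,z)$ on $\Sigma$, in which:
\begin{enumerate}
\item[(i)] $g=-dt^2+dx^2+dy^2+O(\delta)$, and $du_\omega=dt-\omega\cdot dz+O(\delta)$ almost everywhere;
\item[(ii)] parallel transport along any gentle curve is $I+O(\delta)$;
\item[(iii)] if $R<1$ and $\D_R$ is compact, the coordinates cover $[0,R/4]\times B_{R/4}$.
\end{enumerate}
\end{theorem}

The hypothesis is scale invariant and the constants are absolute. The theorem is an analogue without symmetry, for small data, of the metric bounds in \cite[Section 5]{AGS}.

The second part describes the solutions in these coordinates. Write $\Psi=(\mathbf t,\mathbf x,\mathbf y)$, and for $Z\subset\R^{1+2}$ let
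$$\mathsf E_N(Z)=\int_{\D\cap\Psi^{-1}(Z)}T(\nabla\mathbf t,\nabla\mathbf t)\,d\mathrm{vol}$$
be the time integrated energy of the development of $\bD_N$ in $Z$.

\begin{theorem}[Symmetry breaking]\label{thm:break}
There are numbers $c_n>0$, compact sets $Z_n$, and open neighbourhoods $\hat Z_n\supset Z_n$ shrinking to the origin, with the following property. Let $0<R<1$ and $N\ge n\ge n(R)$, and suppose that $\D_R$ is compact in the development of $\bD_N$. Then, after possibly replacing $\bD_N$ by its mirror image,
$$\mathsf E_N(Z_n)\ge c_n,\qquad \mathsf E_N(\text{mirror image of }\hat Z_n)\le c_n/n .$$
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Compactness of $\D_R$ says that no singularity forms over $B_R$, and no norm of the solution is assumed to be bounded. Theorem \ref{thm:break} thus gives an alternative. Either smooth data of arbitrarily small energy form singularities, contrary to the conjecture of \cite{AGS}, or smooth approximations of $\bD_\infty$ do not determine its future.
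\item We do not decide this alternative, and the conjecture remains open. What we show is that it cannot be reached through a critical well-posedness theorem of the kind known for wave maps. An existence theorem without continuous dependence is not excluded.
\item Our $s_0$ is very close to $1$. Heuristically, a packet of frequency $\lambda$ in $H^s$ deflects light by the angle $\lambda^{-2(s-1)}$, while it diffracts by $\lambda^{-1/2}$. This suggests ill-posedness for all $s<5/4$. We do not prove this.
\end{enumerate}
\end{remark}

The data $\bD_\infty$ consist of thin beams on the $x$-axis. They accumulate at the origin, travel in alternating directions, and have rapidly decreasing energies $\ep_n$. In $2+1$ dimensions a body deflects a passing ray by an angle comparable to its energy, however small the impact parameter \cite{DJH}. So if beam $n+1$ passes beam $n$ on either side, beam $n$ leaves the axis at an angle of size $\ep_{n+1}$. It then misses beam $n-1$ by much more than the width of either, and deflects it by $\ep_n$. In $\bD_N$ we tilt beam $N$ very slightly to start this process.

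The beams are much too concentrated for perturbation theory. We control them through their holonomy, and the following three points are the main ones.
\begin{itemize}
\item The dominant energy condition makes holonomy monotone. This principle is due to Carroll, Farhi, Guth and Olum \cite{CFGO} for particles, and to Menotti and Seminara \cite{MS} for continuous matter. Applied to past light cones, it gives Theorem \ref{thm:apriori}.
\item If the holonomy of a beam is almost a null rotation, its translation part forces the energy into a small cap on the light cone.
\item After an encounter, two angles read off from the holonomy satisfy a closed pair of differential inequalities. These show that the beams separate with only a polynomial loss.
\end{itemize}
The idea that errors may climb from infinitely small scales in finite time goes back to Lorenz \cite{Lor}. An ill-posedness proof by an infinite sequence of shifts was given for conservation laws by Bressan \cite{Bre}.

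The paper is organized as follows. Section \ref{sec:hol} contains the monotonicity of holonomy, and Section \ref{sec:shadow} the proof of Theorem \ref{thm:apriori}. The data are constructed in Section \ref{sec:data}. Section \ref{sec:stage} describes the vacuum region at one stage of the chain. The beams are localized in Section \ref{sec:loc} and separated in Section \ref{sec:sep}. Theorem \ref{thm:break} is proved in Section \ref{sec:ind}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

Implicit constants are absolute unless stated otherwise, and $\delta$ is a fixed small absolute constant.

\section{Holonomy}\label{sec:hol}

\subsection{The variation formula}

An \emph{affine frame} at $p$ is an affine isometry of $T_pM$ onto Minkowski space $\R^{1+2}$. We write $X(p)=(X^0,X')=(X^0,X^1,X^2)$ for the image of $0\in T_pM$. Affine frames are transported along curves by Cartan development: the linear part is parallel, and $dX$ is the parallel coframe.

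Given a curve $\lambda$ and affine frames at its two ends, let $U(\lambda)$ be the isometry of $\R^{1+2}$ which takes the transported initial frame to the final frame. Its linear part is the matrix of parallel transport. If $\lambda'$ follows $\lambda$, the composite curve has $U(\lambda')U(\lambda)$.

Let $\rot(P,X)$ be the Killing field $Y\mapsto P\times(Y-X)$, where $\times$ is the Lorentzian cross product. In three dimensions the curvature is determined by the Einstein tensor $T$. On an area element $v\wedge w$ at $p$, the curvature of the affine connection is $\rot(P,X(p))$ with $P=-T(v\times w,\cdot)^\sharp$, up to a sign fixed by the orientation.

Consider a Lipschitz family of curves $\lambda_\mu$ whose ends are fixed, or move in flat regions carrying parallel frames. The usual formula for the variation of parallel transport reads
\begin{equation}\label{eq:var}
\frac{dU}{d\mu}U^{-1}=\int_{\lambda_\mu}\rot(P,X).
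\end{equation}
Here $P$ corresponds to $\pr_\mu\lambda\wedge\dot\lambda$, and $P$ and $X$ are expressed in the final frame, transported back along $\lambda_\mu$.

Lorentz transformations act on the circle of null directions $(1,\cos\theta,\sin\theta)$. The generator $P\times$ moves the direction of $L$ with angular speed $-\langle P,L\rangle/L^0$, for a suitable orientation of the circle. Fix a future null vector $L$ in the initial frame, extend it by parallel transport along each curve, and let $\theta$ be the direction of $UL$. Then \eqref{eq:var} gives
\begin{equation}\label{eq:angle}
\frac{d\theta}{d\mu}=\frac1{(UL)^0}\int_{\lambda_\mu}\mathrm{vol}(J,\pr_\mu\lambda,\dot\lambda),\qquad J=-T(L,\cdot)^\sharp .
\end{equation}
By the dominant energy condition, $J$ is future causal or zero. Hence \emph{$\theta$ is monotone when the curves sweep an achronal surface in one direction.}

\subsection{Monotonicity}

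Since $M$ is contractible, the holonomy of a loop has a canonical lift acting on $\theta\in\R$. Projection along a timelike vector field identifies achronal surfaces with subsets of $\Sigma$, and orients them.

\begin{lemma}\label{lem:mono}
Let $S$ be an achronal Lipschitz graph over a closed square. Suppose that the lifted holonomy of $\pr S$ moves every direction by at most $\delta'\ll1$. Then a piecewise smooth simple arc in $S$, with only its endpoints on $\pr S$, has the same parallel transport as either boundary arc joining these endpoints, up to a factor $I+O(\delta')$.
\end{lemma}

\begin{proof}
Call a lifted transformation $H$ positive if $H\theta\ge\theta$ for all $\theta$. Positive elements form a closed semigroup which is invariant under conjugation. By \eqref{eq:angle}, the positively oriented boundary of the part of $S$ over a triangle has positive holonomy. The same follows for polygons by triangulation, and then for piecewise smooth Jordan curves by approximation.

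The arc cuts $S$ into two discs. Their holonomies $H_1,H_2$, based at an endpoint of the arc, satisfy
$$\theta\le H_1\theta\le H_2H_1\theta\le\theta+\delta' .$$
A Lorentz transformation which moves all null directions by $O(\delta')$ is $I+O(\delta')$. This applies to $H_1$, and hence to $H_2$.
\end{proof}

\section{Shadow coordinates}\label{sec:shadow}

In this section we prove Theorem \ref{thm:apriori}. The \emph{adapted frame} on $\Sigma$ is $(n,e^{-\gamma}\pr_x,e^{-\gamma}\pr_y)$. By \eqref{eq:small}, transport along segments of $\Sigma$ is $I+O(\delta)$ in this frame. In particular the lifted holonomy of the boundary of $[-2,2]^2$ moves directions by $O(\delta)$.

\subsection{Generators}

Let $p\in\D$, and let $z$ attain the maximum in \eqref{eq:u}. Then $p$ lies on the boundary of the future of the half plane $\{w:-\omega\cdot w\ge u_\omega(p)\}$. So $z$ is joined to $p$ by a null geodesic $c$ normal to the edge of this half plane \cite[Chapter 10]{ON}. We call $c$ an \emph{$\omega$-generator} of $p$, with \emph{foot} $z$. It reduces to a point if $p\in\Sigma$. Normalize the parallel covector $\nu=-g(\dot c,\cdot)$ so that $\nu=-\omega\cdot dz$ on $T_z\Sigma$.

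Suppose that $v\in T_pM$ and $w\in T_z\Sigma$ satisfy $\nu(w)<\nu(v)$. Choose a variation field $V$ along $c$, from $w$ to $v$, such that $\nu(V)$ has positive derivative. The varied curves are then timelike. Therefore
\begin{equation}\label{eq:support}
u_\omega(\exp_p\epsilon v)\ge u_\omega(p)+\epsilon\nu(v)-o(\epsilon)\qquad(\epsilon\downarrow0).
\end{equation}
The function $u_\omega$ is upper semicontinuous, and $\nu$ is locally bounded by global hyperbolicity. So \eqref{eq:support} shows that $u_\omega$ is locally Lipschitz, with $du_\omega=\nu$ wherever it is differentiable.

\begin{lemma}\label{lem:three}
Let $\Gamma\subset\D$ be an achronal piecewise smooth arc from $p$ to $p'$, or a single point $p=p'$. Let $\omega\ne\omega'$. Suppose that $u_\omega|_\Gamma$ is maximal only at $p$, and $u_{\omega'}|_\Gamma$ only at $p'$. Then the transport up an $\omega$-generator of $p$, along $\Gamma$, and down an $\omega'$-generator of $p'$ is $I+O(\delta)$ in the adapted frames at the two feet.
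\end{lemma}

\begin{proof}
Let $S$ be the boundary of $J^-(\Gamma)\cup J^-(\Sigma)$. It is an achronal Lipschitz graph which coincides with $\Sigma$ outside $B_1$. It contains $\Gamma$ and the two generators, because $u_\omega$ and $u_{\omega'}$ are strictly less than their maxima on $I^-(\Gamma)$. Prolong the curve from the two feet by the rays in $\Sigma$ of directions $-\omega$ and $-\omega'$, up to the boundary of $[-2,2]^2$. These rays are normal to the convex hull of the shadow of $\Gamma$, so they also lie in $S$.

We check that the resulting arc is simple. The two feet are distinct. Indeed, if they were the same point $z$, the variation above with $v=0$ would put $z+\epsilon w$ in the shadow of $\Gamma$ whenever $\omega'\cdot w>0$. Choosing also $\omega\cdot w<0$ would contradict maximality. Hence the rays are disjoint. The generators cannot cross, since $S$ is achronal, and they meet $\Gamma$ only at its ends.

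Now apply Lemma \ref{lem:mono}. The transport along the rays and along the boundary of the square is $I+O(\delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apriori}}

Let $F_p$ be the adapted frame transported to $p$ along some generator. By Lemma \ref{lem:three} with $\Gamma=\{p\}$, all such frames agree up to $I+O(\delta)$. Hence $du_\omega=(1,-\omega)+O(\delta)$ in the frame $F_p$, and $d\Psi$ is within $O(\delta)$ of the dual frame.

Limits of generators are generators. So near each point the frames $F_p$ are within $O(\delta)$ of a smooth frame. Also $\Psi$ is smooth near $\Sigma$, where generators are short and unique. Mollifying away from $\Sigma$ with a partition of unity, we obtain smooth functions $(t,x,y)$, as close to $\Psi$ as we wish, whose differentials are within $O(\delta)$ of the frame dual to $F_p$. This gives (i).

The vector field $\pr_t$ is timelike. Its past integral curves stay in $\D$ and reach $\Sigma$, where $(x,y)=z$. So $(t,x,y)$ is injective. On the integral curve issued from $z$ we have $u_\omega\le|z|+2t$ for all $\omega$. If $\D_R$ is compact and $|z|<R/4$, this curve must therefore continue up to $t=R/4$. This gives (iii).

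Finally, along a gentle curve of direction $\omega$, the function $u_\omega$ is strictly decreasing and $u_{-\omega}$ is strictly increasing. The curve is therefore achronal, and Lemma \ref{lem:three} with $\omega'=-\omega$ gives (ii). \qed

\subsection{Energy and holonomy}

From now on we use the coordinates $(t,x,y)$. The proof shows that an $\omega$-generator has direction $(1,\omega)+O(\delta)$ throughout, and that transport along it is $I+O(\delta)$.

For a surface $S$ let $\En(S)=\int_ST(\pr_t,\pr_t)\,dA$, with the coordinate area element. All components of $T$ are bounded by a multiple of $T(\pr_t,\pr_t)$. Suppose that gentle curves sweep $S$ once, and that the frames at their ends are within $O(\delta)$ of the coordinate frame. Then \eqref{eq:var}, \eqref{eq:angle} and (ii) give the following two facts.
\begin{enumerate}
\item[(H1)] The linear part of $U$ changes by $O(\En(S))$. The translation part changes by $O(\Lambda\En(S))$, if $|X|\les\Lambda$ on $S$.
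\item[(H2)] If $S$ is uniformly spacelike, $\En(S)$ is comparable to the sum of the changes of $\theta$ for two roughly opposite null directions. In particular $\En(S)\les\delta$.
\end{enumerate}

\section{The initial data}\label{sec:data}

\subsection{The beams}

Let $C_1\ge1$ be the absolute constant of Lemma \ref{lem:sep} below. Put
$$K=4(C_1+8),\qquad b=K(C_1+4),\qquad s_0=1+\frac1{12b^3},\qquad \frac1{q_0}=1-\frac1{4b^3}.$$
The number $\ep_1>0$ is chosen last, and is small in terms of $\delta$ and $b$. Define
$$\ep_{n+1}=\ep_n^b,\qquad t_n=\ep_{n+1}^K,\qquad \ell_n=\ep_{n+3},\qquad z_n=(x_n,0)=\big((-1)^{n+1}t_n,0\big).$$
Then
\begin{equation}\label{eq:ratio}
\ep_{n+1}^K\le t_n/t_{n-1}\le\ep_{n+1}^{3K/4}.
\end{equation}

Fix a smooth cutoff $\chi$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. We prescribe $\phi_0$ and $\dot\phi=e^\gamma\phi_1$. \emph{Beam $n$} is
$$\phi_0=\ep_n^{1/2}\ell_n^2\,\chi\Big(\frac{|z-z_n|}{\ell_n}\Big)\cos\frac{x-x_n}{\ell_n^3},\qquad \dot\phi=-(-1)^n\pr_x\phi_0 .$$
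Its energy and momentum densities $\mathbf e=\frac12(\dot\phi^2+|\nabla\phi_0|^2)$ and $\mathbf m=-\dot\phi\nabla\phi_0$ satisfy
\begin{equation}\label{eq:beam}
\int\mathbf e\sim\ep_n,\qquad \|\mathbf e\|_{L^{q_0}}\les\ep_n^{1/2},\qquad |\mathbf e-(-1)^n\mathbf m_1|+|\mathbf m_2|\les\ep_n .
\end{equation}
Its $H^{s_0}\times H^{s_0-1}$ norm is $O(\ep_n^{1/4})$.

For $\bD_\infty$ we take the sum of all the beams. For $\bD_N$, $N\ge3$, we take beams $1,\dots,N$, and rotate beam $N$ about its centre by the angle
$$\vartheta=\ep_{N+1}.$$
In both cases we add the image of the whole configuration under the half turn about $(5,0)$. This copy makes the total momentum vanish and has no other role.

\subsection{The constraints}

In the rest of this section, constants may depend on $q_0$. Identify $\R^2$ with $\mathbb C$ and put $\kk=k_{11}-ik_{12}$. The constraints are
$$\bar\pr\kk=-\tfrac12e^\gamma\bar{\mathbf m},\qquad -\Delta\gamma=f:=\mathbf e+e^{-2\gamma}|\kk|^2,$$
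where $\bar{\mathbf m}=\mathbf m_1-i\mathbf m_2$. We solve them in the form
\begin{equation}\label{eq:constraints}
\kk(z)=-\frac1{2\pi}\int\frac{e^\gamma\bar{\mathbf m}(w)}{z-w}\,dw,\qquad \gamma(z)=-\frac1{2\pi}\int\log|z-w|\,f(w)\,dw .
\end{equation}

Consider the continuous $\gamma$ which are invariant under the half turn and satisfy $\sup|\gamma|/\log(3+|z|)\le1/10$. For these, $\int e^\gamma\mathbf m=0$. Let $q_1=2q_0/(2-q_0)\ge2q_0$. The Hardy--Littlewood--Sobolev inequality gives
$$\|\kk\|_{L^{q_1}}+\sup_{|z|\ge20}|z|^2|\kk|\les\|\mathbf e\|_{L^{q_0}}\les\ep_1^{1/2}.$$
So $f$ is $O(\ep_1^{1/2})$ in $L^{q_0}$ and decays faster than $|z|^{-3}$. The same estimates for differences show that \eqref{eq:constraints} is a contraction in this weighted norm. Its fixed point is a Lipschitz function of $(\mathbf e,\mathbf m)\in L^{q_0}$, with values in $W^{2,q_0}_{loc}\times W^{1,q_0}_{loc}$.

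The data $\bD_N$ are therefore smooth and asymptotically flat. Since $s_0-1<2-2/q_0$, they converge to $\bD_\infty$ in $H^{s_0}_{loc}$, and they tend to the flat data as $\ep_1\to0$. By uniqueness of the fixed point, $\bD_\infty$ is its own mirror image.

We have $|\nabla\gamma|+|\kk|\les|z|^{-1}*f$. The integral of $|z-w|^{-1}$ over a segment has only a logarithmic singularity in $w$. Hence \eqref{eq:small} holds when $\ep_1$ is small.

\subsection{The axis}

Let $\Phi$ rotate each point $z$ about $z_N$ by the angle $\vartheta\chi(|z-z_N|/t_N)$, and act in the same way near the copy of $z_N$. It preserves area, and $D\Phi=I+O(\vartheta)$. The \emph{axis} $\ax$ is the image of $\{y=0\}$ under $\Phi$. It passes through the origin and bisects every beam. The \emph{axis frame} is obtained by transporting along $\ax$ the adapted frame at the origin, with $X(0)=0$.

\begin{lemma}\label{lem:axis}
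On $\ax\cap B_1$, the axis frame differs from the adapted frame by a boost of size $O(\delta)$ in the $x$ direction, up to an error $O(\delta\vartheta)$.

Extend the axis frame along the lines $x=\mathrm{const}$. If $t_{N-1}/10\le|x|\le1/10$ and $|y|\le10|x|$, then $X(x,-y)$ is the mirror image of $X(x,y)$ up to $O(\delta\vartheta|x|)$. The constants are absolute.
\end{lemma}

\begin{proof}
Let $(\gamma_0,\kk_0)$ be the solution with beam $N$ not rotated. It is mirror symmetric, so for it both statements hold without error.

The pair $(\gamma\circ\Phi,\kk\circ\Phi)$ solves \eqref{eq:constraints} with the unrotated sources, up to three changes. The source $\mathbf m$ and the kernel $(z-w)^{-1}$ are multiplied by $1+O(\vartheta)$, and $\log|z-w|$ is changed by $O(\vartheta)$. The contraction estimate gives, on bounded sets,
$$|\gamma\circ\Phi-\gamma_0|\les\vartheta\ep_1^{1/2},\qquad |(\nabla\gamma)\circ\Phi-\nabla\gamma_0|+|\kk\circ\Phi-\kk_0|\les\vartheta\,|z|^{-1}*\tilde f .$$
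Here $\tilde f$ decays like $f$, and $\|\tilde f\|_{L^{q_0}}\les\ep_1^{1/2}$. So, for small $\ep_1$, transport along the image of a segment differs from the unrotated transport by $O(\delta\vartheta)$. Integrating the coframe, we find that $X$ differs by $O(\delta\vartheta|x|+\vartheta t_N)$. Finally $t_N\le\delta t_{N-1}$.
\end{proof}

\subsection{The holonomy of a beam}

A \emph{null rotation about a null line} is an isometry $\exp\rot(cL,X_0)$, where the line is $X_0+\R L$. It fixes this line pointwise.

\begin{lemma}\label{lem:beam}
In the adapted frame at $z_n$, the holonomy around beam $n$ is a null rotation about the null line through $X(z_n)$ in the direction of the beam. The error is $O(\ell_n/t_n)$ in the linear part and $O(\ell_n)$ in the translation part.
\end{lemma}

\begin{proof}
Rotate the coordinates so that the beam moves in the $+x$ direction. Write $(n,e_1,e_2)$ for the adapted frame and put $L=n+e_1$. Along $\Sigma$,
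$$\nabla L=\beta L+\varsigma e_2,\qquad \beta_i=e^{-\gamma}k_{i1},\qquad \varsigma_1=e^{-\gamma}k_{12}-\pr_y\gamma,\quad \varsigma_2=e^{-\gamma}k_{22}+\pr_x\gamma .$$
Since $k$ is trace free, $\operatorname{div}\varsigma=\operatorname{curl}\beta$.

The curvature applied to $L$ is $\pm P\times L$ with $P=(\mathbf e,\mathbf m)$. By \eqref{eq:beam} it is $O(1)$ on the disc $|z-z_n|\le t_n/2$, which contains no other beam. Its components along $e_2$ and $L$ are $d\varsigma-\beta\wedge\varsigma$, and $d\beta$ plus a product of $\varsigma$ with a connection coefficient. So on this disc
$$|\operatorname{div}\varsigma|+|\operatorname{curl}\varsigma|\les(|\nabla\gamma|+|k|)\,|\varsigma|+1 .$$
Put $\tilde\varsigma=\chi(|z-z_n|/t_n)\varsigma$. Since $q_1>2$, the Cauchy integral formula gives
$$\|\tilde\varsigma\|_{L^\infty}\les\ep_1^{1/2}\|\tilde\varsigma\|_{L^\infty}+t_n^{-1}\|\varsigma\|_{L^{q_1}}+1 .$$
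Hence $|\varsigma|\les t_n^{-1}$ on the beam. The direction of $L$ is therefore parallel along segments in the beam, up to $O(\ell_n/t_n)$.

In \eqref{eq:var}, $P$ is thus a multiple of $L(z_n)$ up to an error of integral $O(\ell_n/t_n)$, and $X=X(z_n)+O(\ell_n)$. The lemma follows.
\end{proof}

\section{One stage of the chain}\label{sec:stage}

Fix $N$ and assume that $\D_R$ is compact. We use the coordinates of Theorem \ref{thm:apriori}, chosen within $\delta\vartheta t_N$ of $\Psi$.

\subsection{The vacuum region}

Let $2\le n\le N$ and $100t_{n-1}\le R$. At \emph{stage $n$} we divide all lengths by $t_{n-1}/2$. We also reflect $x$, if necessary, so that beam $n$ moves to the right. Beam $n-1$ is then at $(2,0)$ and moves to the left. Put
$$r=4t_n/t_{n-1},\qquad \eta=\ep_{n+1}^{K/2},$$
so that $r\le\eta$ by \eqref{eq:ratio}. Let $D_1$ and $D_2$ be the discs of radius $r$ about $(0,0)$ and $(2,0)$. The first contains the beams $n,\dots,N$, and the second contains beam $n-1$. No other beam influences the region $0\le t\le3/2$, $|z|\le6$.

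In this region, let $E$ be the complement of $I^+(D_1\cup D_2)$. The field $\phi$ vanishes on $E$, so the curvature vanishes there. The set $E$ is closed under moving to the past.

Cut $\Sigma$ along the axis to the left of $D_1$ and to the right of $D_2$. The axis frame between the two discs extends to a parallel affine frame on the part of $E$ over the cut plane. This defines $X$ there. By Lemma \ref{lem:axis}, the centre of $D_2$ has $X^2=O(\delta\vartheta)$. We apply a boost of size $O(\delta)$, a rotation of size $O(\delta\vartheta)$ and a dilation by $1+O(\delta)$, so that the two centres are at
$$X=0\qquad\text{and}\qquad X=A:=(0,2,0).$$

\begin{lemma}\label{lem:vac}
\begin{enumerate}
\item[(i)] The parallel frame is $I+O(\delta)$ on $E$. If the segment between the projections of $p,p'\in E$ avoids the discs and the cuts, then
$$X(p)-X(p')=p-p'+O(\delta|p-p'|).$$
\item[(ii)] Let $p\in E\cap\pr J^+(D_1)$ have $t>0$, and not lie within an angle $1/5$ of the cut. Then $X(p)=\tau(1,\omega)+O(r)$ for some $\tau\ge0$ and some unit vector $\omega$. The same holds for $D_2$, with $X(p)-A$.
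\item[(iii)] There is a constant $C_0$ such that every $Y$ with $Y^0\in[\frac14,\frac{11}{10}]$, $Y^1\in[\frac14,\frac74]$, $|Y^2|\le3$ and
\begin{equation}\label{eq:gap}
Y^0\le\min(|Y'|,|Y'-A'|)-C_0r
\end{equation}
is $X(p)$ for some $p\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A generator of $p\in E$ lies in $E$. It is homotopic in $E$ to its projection on $\Sigma$ followed by a $t$-line. Transport is $I+O(\delta)$ along the generator, and also along its projection, which is gentle. So it is $I+O(\delta)$ along the $t$-line. Together with \eqref{eq:small}, this gives the first claim.

For the second, join $p$ to $p'$ by two $t$-lines and a segment at the height $\max(0,\min(t,t')-2|z-z'|)$. This path lies in $E$ and has length $O(|p-p'|)$.

(ii) The point $p$ lies on a null geodesic in $E$ which leaves $\pr D_1$ normally. Over a thin radial sector the parallel frame is $I+O(\delta)$, so the direction of this geodesic stays within $O(\delta)$ of the radial one. It therefore avoids the cut. It develops to a null segment starting at $X=O(r)$.

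(iii) By (i) there is a point of $\Sigma$ with $X'=Y'$. Follow from it the timelike geodesic on which $X'$ is constant. By (ii) and \eqref{eq:gap}, this geodesic does not reach the boundary of $E$ before $X^0=Y^0$.
\end{proof}

\subsection{The inductive statement}

A \emph{crossing} is a curve which runs from the part of $E$ in $\{y<0\}$ to the part in $\{y>0\}$. We compute its transport $U$ with the frames just defined. It is unchanged when the curve is deformed within $E$. We orient the circle of null directions so that $\theta$ increases when a crossing moves to the right.

Let $W$ be the transport of a crossing in $E$ which passes to the left of $D_1$. By (H1) and (H2), its linear part satisfies $|W-I|\sim\ep_n$.

By Lemmas \ref{lem:axis} and \ref{lem:beam}, a crossing in $E$ to the right of $D_2$ has
\begin{equation}\label{eq:target}
U=H'+O(\eta).
\end{equation}
Here $H'$ is a null rotation about a line through $A$, with direction $L_-=(1,-1,0)+O(\delta\vartheta)$.

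We shall prove the following statement, by downward induction on $n$.

\medskip
\noindent$(\mathrm I_n)$ \emph{There is a null rotation $H$ about the line $\R L_+$, where $L_+=(1,\cos\alpha,\sin\alpha)$, such that
\begin{equation}\label{eq:In}
|\alpha|\sim\ep_{n+1},\qquad |H-W|\les\ep_{n+1}\ \text{ for the linear parts}.
\end{equation}
There are also $\kappa_0\in\{0,\pm\frac1{10}\}$ and $\xi_0\in[-2,\frac1{100}]$ such that every crossing
\begin{equation}\label{eq:oldline}
t=h(y),\qquad x+\kappa_0y=\xi_0,\qquad |y|\le2,
\end{equation}
with $|h'|\le\frac1{100}$ and $\frac14\le h\le\frac{21}{20}$, has $|U-H|\le\eta$.}
\medskip

The constants in \eqref{eq:In} are absolute, and in particular independent of $n$ and $N$.

Statement $(\mathrm I_N)$ holds with $\kappa_0=0$ and $\xi_0=-2$. Indeed, the crossings \eqref{eq:oldline} then lie in $E$, and $D_1$ contains only beam $N$. Lemmas \ref{lem:axis} and \ref{lem:beam} give the claim, with $|\alpha|=\vartheta(1+O(\delta))$.

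\section{Localization of the beams}\label{sec:loc}

Assume $(\mathrm I_n)$, and put $\eta'=|\alpha|^{-3}\eta^{1/2}$. A \emph{gap curve} is a smooth curve $\Gamma\subset E$ of the form
$$t=h(y),\qquad x=x_\Gamma(y),\qquad |y|\le2,$$
such that $\frac25\le h\le\frac{21}{20}$, $|h'|+|x_\Gamma'|+|x_\Gamma-1|\les\delta$, and $X(\Gamma)$ satisfies \eqref{eq:gap}. On the surface $t=h(y)$, let $\Omega_1$ be the region between the crossing \eqref{eq:oldline} and $\Gamma$. Let $\Omega_2$ be the region between $\Gamma$ and $x=4$.

\begin{lemma}\label{lem:cap}
There are sets $\mathcal K_i\subset\Omega_i$ with $\En(\Omega_i\setminus\mathcal K_i)\le\eta'$ and the following property. Each point of $\mathcal K_1$ is within $O(\delta|\alpha|)$ of a point $p'\in E$, with the same $t$ and $y$, for which
$$X(p')=\tau L_++O(\delta|\alpha|)\qquad\text{for some }\tau .$$
The same holds for $\mathcal K_2$, with $X(p')=A+\tau(1,-1,0)+O(\delta|\alpha|)$.
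\end{lemma}

\begin{proof}
We treat $\Omega_1$. The proof for $\Omega_2$ is the same, with \eqref{eq:target} in place of $(\mathrm I_n)$, since $\vartheta\les|\alpha|$.

Extend the affine frame from $\Gamma$ to $\Omega_1$ along the lines $y=\mathrm{const}$. This defines the position $X$ and the future causal momentum density $P$ on $\Omega_1$. Note that $P^0\sim T(\pr_t,\pr_t)$.

Let $V(y)$ be the transport along \eqref{eq:oldline} up to the height $y$, and then horizontally to $\Gamma$. By \eqref{eq:var},
\begin{equation}\label{eq:V}
V'V^{-1}=-\int\rot(P,X)\,dx,\qquad V(-2)=I,\qquad V(2)=H+O(\eta).
\end{equation}

\emph{Step 1: the momentum is almost parallel to $L_+$.} The direction of $V(y)L_+$ is monotone in $y$. Its total change is $O(\eta)$, because $H$ fixes $L_+$. So it stays within $O(\eta)$ of the direction of $L_+$. By \eqref{eq:angle} and (H2),
$$\int_{\Omega_1}|\langle P,L_+\rangle|\les\eta .$$
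For a future causal vector, $|P-P^0L_+|^2\les P^0|\langle P,L_+\rangle|$. Hence
\begin{equation}\label{eq:parallel}
\int_{\Omega_1}|P-P^0L_+|\les\eta^{1/2}.
\end{equation}

\emph{Step 2: a first moment is small.} Define the linear functions
$$\mathsf u(Y)=-\langle L_+,Y\rangle,\qquad \mathsf w(Y)=-Y^1\sin\alpha+Y^2\cos\alpha .$$
The field $\rot(L_+,X)$ preserves $\mathsf u$, and changes $\mathsf w$ at the rate $\pm(\mathsf u-\mathsf u(X))$ with a fixed sign. By \eqref{eq:parallel}, replacing $P$ by $P^0L_+$ in \eqref{eq:V} changes $V(2)$ by $O(\eta^{1/2})$. After this replacement, $V(2)$ maps the origin to a point with $\mathsf w=\pm\int P^0\mathsf u(X)$. But $H$ fixes the origin. Therefore
\begin{equation}\label{eq:moment}
\Big|\int_{\Omega_1}P^0\,\mathsf u(X)\Big|\les\eta^{1/2}.
\end{equation}

\emph{Step 3: the weight is almost nonnegative.} Let $p\in\Omega_1$ with $P(p)\ne0$. Move to the left from $\Gamma$, along the line through $p$, up to the first point $p'$ on the boundary of $E$. It is reached before $p$.

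Along this segment $|X'-A'|-X^0$ increases. So by \eqref{eq:gap} and Lemma \ref{lem:vac}(ii), $p'$ lies on the boundary of $J^+(D_1)$, and not on that of $J^+(D_2)$. It is not within an angle $1/5$ of the cut, since the segment would then have crossed $I^+(D_1)$. Thus $X(p')=\tau(1,\omega)+O(r)$ with $\tau\sim1$.

From $p'$ to $p$, the function $\mathsf u(X)$ increases at the rate $1+O(\delta)$, by Theorem \ref{thm:apriori}(ii). Consequently
\begin{equation}\label{eq:weight}
\mathsf u(X(p))+Cr\gtrsim|p-p'|+|\omega-(\cos\alpha,\sin\alpha)|^2 .
\end{equation}
Let $\mathcal K_1$ be the set where $P\ne0$ and $\mathsf u(X)\le\delta^2\alpha^2$. Since $r\le\eta\le\delta^2\alpha^2$, its points have the stated property by \eqref{eq:weight}. By \eqref{eq:moment} and \eqref{eq:weight},
$$\En(\Omega_1\setminus\mathcal K_1)\les\delta^{-2}\alpha^{-2}\eta^{1/2},$$
which is at most $\eta'$ for small $\ep_1$.
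\end{proof}

\section{Separation after an encounter}\label{sec:sep}

This section is scale invariant. Let $|h'|\le\frac1{100}$, and use the coordinates
$$\sigma=t-h(y),\qquad \xi=x+y/10,\qquad y .$$
The lines on which $\sigma$ and $\xi$ are constant are gentle. We assume that their ends lie in flat regions with parallel frames $I+O(\delta)$, and write $U(\sigma,\xi)$ for their transport.

Let $L_\pm=(1,\pm1,0)+O(\delta)$ be future null vectors. Define, up to additive constants,
$$\theta_+=\text{direction of }UL_-,\qquad \theta_-=-(\text{direction of }U^{-1}L_+).$$
Thus $\pr_\xi\theta_+$ measures the energy moving to the right, and $\pr_\xi\theta_-$ the energy moving to the left. By \eqref{eq:angle},
\begin{equation}\label{eq:order}
\theta_+\text{ and }\theta_-\text{ are nondecreasing along paths with }|d\sigma|\le\tfrac35\,d\xi,
\end{equation}
because the corresponding lines sweep spacelike surfaces.

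\begin{lemma}\label{lem:sep}
There is an absolute constant $C_1$ with the following property. Let $\varrho(\sigma)=\varrho_0+(\sigma-\sigma_0)/100$. Suppose that
$$\theta_+\ge-\epsilon,\qquad \theta_-\le\epsilon\qquad\text{for }\sigma_0\le\sigma\le\sigma_1,\ \ |\xi-\xi_*|\le\varrho(\sigma),$$
and that $|\theta_\pm|\le\epsilon$ on the part of this region where $\sigma=\sigma_0$. Then, for each $\sigma\in[\sigma_0,\sigma_1]$,
$$\sup_{|\xi-\xi_*|\le\varrho/2}|\theta_\pm|+\En\big(\{\sigma\}\times\{|\xi-\xi_*|\le\varrho/2\}\big)\les\epsilon\,(\varrho/\varrho_0)^{C_1}.$$
\end{lemma}

\begin{proof}
Extend $L_-$ from the lower end of each line, and $L_+$ from the upper end, by parallel transport. They remain $(1,\pm1,0)+O(\delta)$. Write $T_{\pm\pm}$ for the components of $T$ on these vectors, and let $e$ be a unit vector orthogonal to both.

By \eqref{eq:angle}, for any constant $v$,
$$(\pr_\sigma+v\pr_\xi)\theta_\pm=\mu_\pm\int T\big(L_\mp,\nabla(\xi-v\sigma)\big)\sqrt{|g|}\,dy,\qquad \mu_\pm=1+O(\delta).$$
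If $|v|\le1/100$, then $\nabla(\xi-v\sigma)=a_+L_+-a_-L_-+a_0e$, with $a_\pm\in[\frac14,1]$ and $|a_0|\le1$. The dominant energy condition gives $T(L_\pm,e)^2\les T_{\pm\pm}T_{+-}$. Hence
$$T\big(L_-,\nabla(\xi-v\sigma)\big)\le CT_{+-},\qquad T\big(L_+,\nabla(\xi-v\sigma)\big)\ge-CT_{+-}.$$
Moreover $\int T_{+-}\,dy$ is bounded by a multiple of each of $\pr_\xi\theta_+$ and $\pr_\xi\theta_-$. We obtain
\begin{equation}\label{eq:pair}
(\pr_\sigma+v\pr_\xi)\theta_+\le C\pr_\xi\theta_-,\qquad (\pr_\sigma+v\pr_\xi)\theta_-\ge-C\pr_\xi\theta_+ .
\end{equation}

Take $\xi_*=0$. The function $F=\epsilon+\theta_+$ is nonnegative and nondecreasing in $\xi$. The function $G=\epsilon-\theta_-$ is nonnegative and nonincreasing in $\xi$. Put
$$\bar F(\sigma)=\int_0^1F(\sigma,w\varrho)\,dw,\qquad \bar G(\sigma)=\int_0^1G(\sigma,-w\varrho)\,dw .$$
The first inequality in \eqref{eq:pair}, with $v=w/100$, gives
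$$\bar F'\le\frac C\varrho\big(G(\sigma,0)-G(\sigma,\varrho)\big)\le\frac C\varrho\,\bar G .$$
In the same way $\bar G'\le C\bar F/\varrho$. Hence $\bar F+\bar G\le4\epsilon(\varrho/\varrho_0)^{100C}$.

By monotonicity, $F\le2\bar F$ and $G\le2\bar G$ on $|\xi|\le\varrho/2$. This bounds $\theta_\pm$, and (H2) then bounds the energy.
\end{proof}

\section{Symmetry breaking}\label{sec:ind}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
If $3\le n\le N$ and $100t_{n-2}\le R$, then $(\mathrm I_n)$ implies $(\mathrm I_{n-1})$.
\end{proposition}

\begin{proof}
Reflecting $y$ if necessary, we may assume that $\alpha>0$.

\emph{Step 1: the beams miss each other.} By Lemma \ref{lem:vac}, there is a gap curve $\Gamma$ which develops onto the line
$$X^0=1-C_0r,\qquad X^1=1 .$$
Write $\Gamma(w)$ for its point with $X^2=w$, and $t=h(y)$ for the corresponding surface.

Let $p'$ be as in Lemma \ref{lem:cap} for $\mathcal K_1$. Let $p''\in\Gamma$ have the same $t$ and $y$, and put $d=|p''-p'|$. Comparing $X^0$ and $X^1$ at these two points gives
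$$1-\tau=O(\delta d+\delta\alpha),\qquad 1-\tau=d+O(\delta d+\delta\alpha).$$
So $d=O(\delta\alpha)$, and $X^2(p'')=\alpha+O(\delta\alpha)$. Thus $\mathcal K_1$ lies within $O(\delta\alpha)$ of $\Gamma(\alpha)$. In the same way $\mathcal K_2$ lies within $O(\delta\alpha)$ of $\Gamma(0)$.

We now use the coordinates $(\sigma,\xi)$ of Section \ref{sec:sep}. Let $\xi_*$ be the value of $\xi$ at $\Gamma(\alpha/2)$. Then
$$\xi=\xi_*+\alpha/20+O(\delta\alpha)\ \text{ on }\mathcal K_1,\qquad \xi=\xi_*-\alpha/20+O(\delta\alpha)\ \text{ on }\mathcal K_2 .$$
A line with $\sigma=0$ and $|\xi-\xi_*|\le\alpha/100$ meets $\Gamma$ once. Its lower part lies in $\Omega_2$, to the right of $\mathcal K_2$. Its upper part lies in $\Omega_1$, to the left of $\mathcal K_1$. Complete each part to a crossing by an arc of $\Gamma$, which has trivial transport. Lemma \ref{lem:cap} and (H1) show that these two crossings have transports $H'+O(\eta')$ and $H+O(\eta')$. Therefore
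\begin{equation}\label{eq:middle}
U(0,\xi)=HH'+O(\eta')\qquad\text{for }|\xi-\xi_*|\le\alpha/100 .
\end{equation}
The lines $\xi=\xi_*\mp\frac12$ lie to the left of both caps and to the right of both caps, respectively. So
\begin{equation}\label{eq:sides}
U(0,\xi_*-\tfrac12)=H+O(\eta'),\qquad U(0,\xi_*+\tfrac12)=H'+O(\eta').
\end{equation}

\emph{Step 2: separation up to unit distance.} Normalize $\theta_\pm$ so that they vanish when $U=HH'$. Since $H'$ fixes $L_-$, the angle $\theta_+$ also vanishes for $U=H$. Since $H$ fixes $L_+$, the angle $\theta_-$ also vanishes for $U=H'$.

By \eqref{eq:order}, \eqref{eq:middle} and \eqref{eq:sides}, Lemma \ref{lem:sep} applies for $0\le\sigma\le\frac14$, with $\varrho_0=\alpha/100$ and $\epsilon=C\eta'$. Averaging in $\xi$, we find $\xi$ within $\alpha/200$ of $\xi_*$ such that the strip $\{\xi\}\times\{0\le\sigma\le\frac14\}$ has $\En\les\eta'\alpha^{-C_1-1}$. The choice of $K$ makes this at most $\alpha$. By (H1), applied first to this strip and then on $\sigma=\frac14$,
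\begin{equation}\label{eq:quarter}
U(\tfrac14,\xi)=HH'+O(\alpha)\qquad\text{for }|\xi-\xi_*|\le\tfrac1{800}.
\end{equation}

\emph{Step 3: separation up to the next scale.} Let $\Lambda=t_{n-2}/t_{n-1}$, so that beam $n-2$ is at $(-2\Lambda,0)$. By \eqref{eq:ratio},
$$\ep_n^{-3K/4}\le\Lambda\le\ep_n^{-K}.$$
Extend $h$ so that it is constant for $|y|\ge3$, and extend the lines to $|y|\le2\Lambda$. Their ends lie in vacuum for $\sigma\le\frac{11}{10}\Lambda$, and we continue the parallel frames there through the two half planes.

The two lines $\sigma=\frac{11}{20}\Lambda$, $\xi=\pm\Lambda$ lie entirely in vacuum. By \eqref{eq:In} and \eqref{eq:target}, the linear parts of their transports are $W=H+O(\alpha)$ on the left, and $H'+O(\eta)$ on the right. By \eqref{eq:order} and \eqref{eq:quarter}, Lemma \ref{lem:sep} applies for $\frac14\le\sigma\le\frac{11}{10}\Lambda$, with $\varrho_0=\frac1{800}$ and $\epsilon=C\alpha$.

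Averaging again, we find $\xi_1=O(1)$ such that the strip
$$\xi=\xi_1,\qquad \tfrac14\le\sigma\le\tfrac{11}{10}\Lambda$$
has $\En\les\alpha\Lambda^{C_1+1}$. This strip contains every crossing of the form \eqref{eq:oldline} for stage $n-1$ with $\xi=\xi_1$. Such a crossing is joined to the line $\sigma=\frac14$ by linear interpolation in $t$.

Measure translations in units of $\Lambda$. By (H1) and \eqref{eq:quarter}, all these crossings have
\begin{equation}\label{eq:far}
U=HH'+O(\alpha\Lambda^{C_1+1})=WH'+O(\alpha\Lambda^{C_1+1}+\Lambda^{-1}).
\end{equation}
By the choice of $b$, the last error is $O(\ep_n^{3K/4})$.

\emph{Step 4: the new direction.} The frames of stage $n-1$ are extended from the axis to the left of $D_1$, while ours are extended from the axis to its right. Before the normalization of Section \ref{sec:stage}, they therefore differ in the upper and lower half planes by the holonomies $B_+$ and $B_-$ of the upper and lower halves of $D_1$.

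A transport $U$ becomes $B_+UB_-^{-1}$ in the new frames. The crossing to the left of $D_1$ becomes trivial, so $W=B_+^{-1}B_-$. Hence \eqref{eq:far} becomes
$$U=B_-H'B_-^{-1}+O(\ep_n^{3K/4}).$$
The first term is a null rotation with direction $B_-L_-$. In the new units, its axis passes within $O(\Lambda^{-1})$ of the origin. We move the axis to the origin, and take the result as the new $H$. The error is then at most $\ep_n^{K/2}$.

By \eqref{eq:angle}, the angle between $L_-$ and $B_-L_-$ is comparable to the integral of $T(L_-,n)$ over the lower half of $D_1$. This region has energy $O(\ep_n)$. It contains half of beam $n$, which moves in the direction opposite to $L_-$, up to $O(\delta)$. So the angle is comparable to $\ep_n$. The normalizations change it only by a factor $1+O(\delta)$ and by a term $O(\delta\vartheta)$.

Finally, the new $W$ is $B_+H'B_-^{-1}+O(\eta)$. Its linear part differs from that of the new $H$ by $O(\ep_n)$, since $B_\pm=I+O(\ep_n)$. Both bounds in \eqref{eq:In} thus hold at stage $n-1$, with constants that do not depend on those of stage $n$.
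\end{proof}

\subsection{Proof of Theorem \ref{thm:break}}

By induction, $(\mathrm I_n)$ holds whenever $2\le n\le N$ and $100t_{n-1}\le R$. We may assume that $\alpha>0$.

Apply Lemma \ref{lem:cap} to the gap curves $x=1$, $t=\mathrm{const}\in[\frac25,\frac9{10}]$. By (H1) and $(\mathrm I_n)$, we have $\En(\Omega_1)\gtrsim\ep_n$. All of this energy, except for at most $\eta'\le\ep_n^4$, lies within $O(\delta\alpha)$ of points $p'\in E$ with
$$X(p')=\tau(1,1,\alpha)+O(\delta\alpha),\qquad \tau=t+O(\delta).$$
It remains to compute the coordinate $y$ at such a point.

By Lemma \ref{lem:vac}(iii), there is $p_0\in E$ with $X(p_0)=(\tau-C_0r,\tau,0)$. We claim that
\begin{equation}\label{eq:y0}
y(p_0)=O(\delta\vartheta).
\end{equation}
Let $z$ be the foot of an $e_2$-generator of $p_0$. Then $z=(\tau,-\tau)+O(\delta)$, and $X(z)$ lies in the causal past of $X(p_0)$. The point $X(p_0)$ is its own mirror image. By Lemma \ref{lem:axis}, if we move the mirror image of $z$ towards the axis by $C\delta\vartheta$, we obtain a point $z_1$ with $X(z_1)$ in the causal past of $X(p_0)$.

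The corresponding past directed geodesic from $p_0$ stays in $E$, is almost straight, and ends at $z_1$. So $z_1\in\Sigma_{p_0}$, and $u_{-e_2}(p_0)\ge u_{e_2}(p_0)-C\delta\vartheta$. The reverse inequality is proved in the same way. This gives \eqref{eq:y0}.

By Lemma \ref{lem:vac}(i), it follows that $y(p')=\alpha\tau+O(\delta\alpha)$. Also $x(p')=t+O(\delta)$. In the coordinates of stage $n$, and for a small absolute constant $c$, put
\begin{align*}
Z_n&=\{\tfrac12\le t\le\tfrac34,\ |x-t|\le\tfrac1{20},\ 2c\ep_{n+1}\le y\le\tfrac1{20}\},\\
\hat Z_n&=\{\tfrac9{20}<t<\tfrac45,\ |x-t|<\tfrac1{10},\ c\ep_{n+1}<y<\tfrac1{10}\}.
\end{align*}
For $\frac12<t<\frac34$ the cap $\mathcal K_1$ lies in $Z_n$. The slices of the mirror image of $\hat Z_n$ lie in $\Omega_1\setminus\mathcal K_1$. Both statements have a margin much larger than the distance between $(t,x,y)$ and $\Psi$.

Integrate in $t$ and restore the units. We obtain $\mathsf E_N(Z_n)\gtrsim\ep_nt_{n-1}$, while the mirror image of $\hat Z_n$ has $\mathsf E_N\les\ep_n^4t_{n-1}$. The theorem follows with $c_n=\ep_n^2t_{n-1}$. \qed

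\section{Ill-posedness in every gauge}\label{sec:main}

We now prove Theorem \ref{thm:main}. Suppose that coordinates $(\tau,\zeta)$ satisfying (a)--(c) exist along some subsequence.

\subsection{Existence of the shadow coordinates}

The limit metric is continuous, and its restriction to $\Sigma$ is Euclidean up to $O(\delta)$. Make a linear change $(\tau,\zeta)\mapsto(c\tau,\zeta+\tau v)$ and decrease $\rho$. We may then assume that, for large $N$, the metrics $g_N$ and $\bar g_N$ are within $O(\delta)$ of the Minkowski metric on
$$\mathcal C=\{\tau\ge0,\ |\zeta|+10\tau\le\rho\}.$$
Past directed causal curves stay in $\mathcal C$ until they reach $\Sigma$. The shadow of $(\tau,\zeta)$ lies between the discs about $\zeta$ of radii $\tau/2$ and $2\tau$. Hence $\mathcal C\subset\D$, and for $R=\rho/100$ the closed set $\D_R$ is contained in $\mathcal C$. So $\D_R$ is compact for both developments, and Theorem \ref{thm:break} applies.

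\subsection{Comparison of the coordinates}

Let $\mathsf J$ be the Jacobian matrix of the coordinates $(t,x,y)$ of Theorem \ref{thm:apriori} with respect to $(\tau,\zeta)$. We claim that
\begin{equation}\label{eq:jac}
\mathsf J=I+O(\delta)\quad\text{on }\mathcal C,
\end{equation}
if $\rho$ is small, uniformly in $N$. This holds on $\Sigma$. By continuity in $\tau$, it is enough to prove it at a point $p=(\tau,\zeta)$, assuming that $|\mathsf J-I|\le1/100$ up to the time $\tau$.

Consider the segments from $p$ to the points $(0,z)$ with $4\tau\le|z-\zeta|\le5\tau$. They lie in $\mathcal C$, and they are gentle in the coordinates $(t,x,y)$. So their parallel transport is $I+O(\delta)$ in those coordinates.

By (b) and H\"older's inequality, the average over $z$ of the integral of $|\pr g_N|$ along these segments is at most
$$C\|\pr g_N\|_{L^\infty L^q}\int_0^\tau\sigma^{-2/q}\,d\sigma,$$
which is less than $\delta$ for small $\rho$. So along one of them the transport is also $I+O(\delta)$ in the coordinates $(\tau,\zeta)$. Comparing the two expressions gives \eqref{eq:jac}. The same argument applies to $\bar g_N$.

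\subsection{Conclusion}

Let $u_\omega$ and $\bar u_\omega$ be the functions \eqref{eq:u} for $g_N$ and $\bar g_N$. By \eqref{eq:jac}, $du_\omega=d\tau-\omega\cdot d\zeta+O(\delta)$ almost everywhere, and this covector is null for $g_N$.

By (a), there are $\kappa_N\to0$ such that the gradient of $u_\omega+\kappa_N\tau$ is timelike for $\bar g_N$. This function therefore increases along the future causal curves of $\bar g_N$. Since it equals $-\omega\cdot z$ on $\Sigma$, we get $\bar u_\omega\le u_\omega+\kappa_N\tau$. The reverse inequality holds for the same reason. Hence the two shadow maps satisfy
\begin{equation}\label{eq:close}
\Psi_N-\bar\Psi_N\to0\quad\text{uniformly on }\mathcal C .
\end{equation}

Fix a large $n$. Pass to a subsequence on which Theorem \ref{thm:break} holds for the same one of the two developments, say $(g_N,\phi_N)$. The other is its mirror image. By \eqref{eq:jac},
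$$\int_{\Psi_N^{-1}(Z_n)}|\pr\phi_N|^2\gtrsim c_n,\qquad \int_{\bar\Psi_N^{-1}(\hat Z_n)}|\pr\bar\phi_N|^2\les c_n/n,$$
with absolute constants. By \eqref{eq:close}, the first domain is contained in the second for large $N$. If $n$ is large enough, $\|\pr\phi_N-\pr\bar\phi_N\|_{L^2}^2\gtrsim c_n$ for all large $N$ in the subsequence. This contradicts (c), and Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AGS} L. Andersson, N. Gudapati and J. Szeftel, Global regularity for the 2+1 dimensional equivariant Einstein-wave map system, \emph{Ann. PDE} 3 (2017), arXiv:1501.00616.

\bibitem{Bre} A. Bressan, An ill posed Cauchy problem for a hyperbolic system in two space dimensions, \emph{Rend. Sem. Mat. Univ. Padova} 110 (2003), arXiv:math/0302227.

\bibitem{CFGO} S. M. Carroll, E. Farhi, A. H. Guth and K. D. Olum, Energy-momentum restrictions on the creation of Gott time machines, \emph{Phys. Rev. D} 50 (1994), arXiv:gr-qc/9404065.

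\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969).

\bibitem{CBM} Y. Choquet-Bruhat and V. Moncrief, Future global in time Einsteinian spacetimes with U(1) isometry group, \emph{Ann. Henri Poincar\'e} 2 (2001), arXiv:gr-qc/0112049.

\bibitem{DJH} S. Deser, R. Jackiw and G. 't Hooft, Three-dimensional Einstein gravity: dynamics of flat space, \emph{Ann. Physics} 152 (1984).

\bibitem{EL} B. Ettinger and H. Lindblad, A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates, \emph{Ann. of Math.} 185 (2017), arXiv:1603.05167.

\bibitem{Hun} C. Huneau, Stability of Minkowski space-time with a translation space-like Killing field, \emph{Ann. PDE} 4 (2018).

\bibitem{HL} C. Huneau and J. Luk, Einstein equations under polarized U(1) symmetry in an elliptic gauge, \emph{Comm. Math. Phys.} 361 (2018), arXiv:1706.09499.

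\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, The bounded $L^2$ curvature conjecture, \emph{Invent. Math.} 202 (2015).

\bibitem{KS} S. Klainerman and S. Selberg, Remark on the optimal regularity for equations of wave maps type, \emph{Comm. Partial Differential Equations} 22 (1997).

\bibitem{KrS} J. Krieger and W. Schlag, \emph{Concentration compactness for critical wave maps}, European Mathematical Society, 2012.

\bibitem{Lin} H. Lindblad, Counterexamples to local existence for quasilinear wave equations, \emph{Math. Res. Lett.} 5 (1998).

\bibitem{Lor} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, \emph{Tellus} 21 (1969).

\bibitem{MS} P. Menotti and D. Seminara, Energy theorem for 2+1 dimensional gravity, \emph{Ann. Physics} 240 (1995), arXiv:gr-qc/9406016.

\bibitem{Mon} V. Moncrief, Reduction of Einstein's equations for vacuum space-times with spacelike U(1) isometry groups, \emph{Ann. Physics} 167 (1986).

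\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem{StT} J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension 2+1, \emph{Comm. Math. Phys.} 298 (2010).

\bibitem{Tao} T. Tao, Global regularity of wave maps II. Small energy in two dimensions, \emph{Comm. Math. Phys.} 224 (2001).

\bibitem{Tat} D. Tataru, Rough solutions for the wave maps equation, \emph{Amer. J. Math.} 127 (2005).

\bibitem{Tou} A. Touati, Einstein vacuum equations with U(1) symmetry in an elliptic gauge: local well-posedness and blow-up criterium, arXiv:2101.09093.

\end{thebibliography}

\end{document}
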